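\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4,parskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{definition}
\newtheorem{Problem}[Theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Picard numbers of surfaces of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 5$ we show that each integer from $1$ to $\frac12d(d-1)^2+d$ is the Picard number of a surface of degree $d$ in $\PP^3$ over $\Q$ with at worst rational double points. The case $d=5$ is a theorem of Sch\"utt. Over number fields we obtain each integer up to $\frac7{12}d^3-2d^{5/2}$, which is asymptotically seven eighths of the Lefschetz bound. The main tool describes divisor classes through the critical points of a plane arrangement.
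\end{abstract}

\maketitle

\section{Introduction}

The Picard number $\rho$ of a complex projective surface lies between $1$ and $h^{1,1}$. The upper bound is a deformation invariant, but $\rho$ is not, and one would like to know which values it takes. We consider surfaces in $\PP^3$. Following \cite{S2}, we allow rational double points and take the geometric Picard number of the minimal resolution. In degree $d$ one has
\[
h^{1,1}=\tfrac13(2d^3-6d^2+7d).
\]

\begin{Problem}\label{prob}
Which integers are Picard numbers of surfaces of degree $d$?
\end{Problem}

For quartics the answer comes from the period map. Sch\"utt \cite{S2} settled the case of quintics: all $45$ values occur, even over $\Q$. His proof goes through the values one by one and uses machine computations. Our first result applies in every degree.

\begin{Theorem}\label{thm1}
Let $d\geq5$. Every integer $r$ with
\[
1\leq r\leq \tfrac12d(d-1)^2+d
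\]
is the Picard number of a surface of degree $d$ defined over $\Q$.
\end{Theorem}

This always accounts for more than three quarters of the interval $[1,h^{1,1}]$, and for $d=5$ it is exactly Sch\"utt's theorem:
\[
\begin{array}{c|cccccc}
d&5&6&7&8&9&10\\ \hline
\frac12d(d-1)^2+d&45&81&133&204&297&415\\
h^{1,1}&45&86&147&232&345&490
\end{array}
\]
In large degree we can go further.

\begin{Theorem}\label{thm2}
Every integer $r$ with
\[
1\leq r\leq \tfrac7{12}d^3-2d^{5/2}
\]
is the Picard number of a surface of degree $d$ defined over a number field. In particular, the proportion of integers in $[1,h^{1,1}]$ which occur is at least $\frac78-o(1)$ as $d\to\infty$.
\end{Theorem}

A dimension count gives no reason to expect this. There are about $d^3/6$ moduli, and a single divisor class usually imposes $p_g\sim d^3/6$ conditions. Even at one condition per class, the moduli run out at about a quarter of $h^{1,1}$. So we have to work on loci of much larger dimension than expected, and still determine the Picard number exactly.

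Our main objects are the surfaces
\begin{equation}\label{eq:S}
\ell_1\cdots\ell_d=w^d
\end{equation}
with linear forms $\ell_i$. Their singularities at infinity and the hyperplane section contribute
\[
\rho_0=1+(d-1)\binom d2
\]
to the Picard number. The difference $h^{1,1}-\rho_0=\binom{d-1}3$ is precisely the number of critical points of $\ell_1\cdots\ell_d$ on the complement of the planes in $\A^3$. We show that these critical points govern the rest of $H^{1,1}$:
\begin{itemize}
\item a critical point on the surface contributes exceptional curves;
\item a critical point whose critical value varies in a family contributes no divisor class to the very general member.
\end{itemize}
For Theorem \ref{thm2} we must also treat critical points off the surface whose values stay constant. There we solve the Gauss--Manin equations explicitly.

Problem \ref{prob} remains open above these ranges. Most of our surfaces are singular, and their models over $\Q$ come from Hilbert's irreducibility theorem. No computer calculations are used.

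Section \ref{s:pic} recalls earlier work and the general tools. Section \ref{s:arr} studies the surfaces \eqref{eq:S}. Sections \ref{s:low} to \ref{s:def} prove Theorem \ref{thm1} in three ranges, and Section \ref{s:high} proves Theorem \ref{thm2}.

\section{Picard numbers of surfaces in $\PP^3$}\label{s:pic}

Throughout, $d\geq5$ and $R=\C[x,y,z,w]$. We put $w=1$ on $\A^3$. A surface of degree $d$ is a surface $S=\{f=0\}\subset\PP^3$ with at worst rational double points. We write $S^\circ$ for its smooth locus, $\tilde S$ for its minimal resolution, $H$ for the hyperplane class and $\mu(S)$ for the total Milnor number, which is the number of exceptional curves.

Let $V=V(S)\subset H^2(\tilde S,\Q)$ be the orthogonal complement of $H$ and the exceptional curves. Then $H^2(S^\circ,\Q)=\Q H\oplus V$, and by Lefschetz' theorem
\begin{equation}\label{eq:rho}
\rho(S)=1+\mu(S)+\dim_\Q(V\cap V^{1,1}).
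\end{equation}
We identify homology and cohomology of $\tilde S$, and divisor classes have rational coefficients.

\subsection{Known values}

The first quintic with $\rho=45$ was found in \cite{S1}; see \cite{Be} for surfaces with $\rho=h^{1,1}$ in general. Smooth quintics are harder to handle, and the value $43$ was reached only recently \cite{YZ}. For $d\geq6$, Heijne \cite{He} computed the Picard numbers of all Delsarte surfaces with rational double points. There are at most $83$ of them in each degree.

Further exact values follow from the Noether--Lefschetz theorems with base locus of Lopez \cite{Lo} and Brevik--Nollet \cite{BN}, which require the base scheme to be cut out in degree less than $d$. In another direction, the constructions of Chmutov \cite{Ch}, Labs \cite{La} and Escudero \cite{Es} produce many singular points. For instance, Labs obtains about $\frac{3j+2}{6j(j+1)}d^3$ points of type $A_j$. Through \eqref{eq:rho} this gives lower bounds for $\rho$ approaching $d^3/2$, but it does not determine $\rho$.

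\subsection{Specialisation}\label{ss:spec}

A family of surfaces of degree $d$ over an irreducible variety is equisingular (locally analytically trivial) over a smooth dense open subset. There the minimal resolutions form a smooth family. On a very general member of an equisingular family over a connected manifold, every divisor class \emph{stays of type $(1,1)$} under parallel transport along all paths.

We use the following result, which goes back to Terasoma \cite{Te}.

\begin{Theorem}[{Andr\'e \cite[Thm.~5.2]{An}, see also \cite{MP}}]\label{thm:spec}
Consider a smooth projective family over a geometrically irreducible variety $B$ over a number field $K$. Some fibre over $B(\bar\Q)$ has the same Picard number as the very general fibre. If $B$ is rational over $K$, there is such a fibre over $B(K)$.
\end{Theorem}

By spreading out, every Picard number of a complex surface of degree $d$ is therefore attained over a number field. We also use that a deformation of rational double points admits a simultaneous minimal resolution after a finite base change \cite{Br}.

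\subsection{Residues}

Let $\Omega$ be the standard generator of $\Omega^3_{\PP^3}(4)$. The space $V^{2,0}$ consists of the forms $\omega_h=\Res(h\Omega/f)$ with $h\in R_{d-4}$. Let $J$ be the Jacobian ideal of $f$ and $\bar J$ its saturation. For $A\in\bar J_{2d-4}$ put
\[
[A]=\Res(A\Omega/f^2)\in H^2(S^\circ,\C).
\]
The next lemma is part of Steenbrink's extension \cite{St} of Griffiths' theory. We recall the argument.

\begin{Lemma}\label{lem:res}
We have $[A]\in V^{2,0}\oplus V^{1,1}$. If $[A]\in V^{2,0}$, then $A\in J$.
\end{Lemma}

\begin{proof}
Residues are primitive, so $[A]\in V_\C$. Since $A\in\bar J$, we can write $A\Omega/f^2=\dd(\sigma_a/f)+\tau_a/f$ with holomorphic forms $\sigma_a,\tau_a$ on the sets of an open cover. The differences $(\sigma_a-\sigma_b)/f$ are logarithmic. Their residues and those of the $\tau_a/f$ form a \v Cech cocycle of the complex $\Omega^1\to\Omega^2$ on $S^\circ$ which represents $[A]$. As $S$ has quotient singularities, these forms extend to $\tilde S$. This proves the first claim.

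If $[A]\in V^{2,0}$, the $(1,1)$-part of the extended class is a combination of exceptional curves. Hence our $1$-cocycle is trivial in $H^1(S^\circ,\Omega^1)=H^1(S^\circ,T_S(d-4))$. Up to sign, it is the coboundary of $A$ for the sequence
\[
0\to T_S(d-4)\to T_{\PP^3}(d-4)|_S\to\OO_S(2d-4)\to0
\]
on $S^\circ$. So $A$ lifts to a section of the middle term, which extends to $S$ by normality. By the Euler sequence and $H^1(S,\OO(d-4))=0$, it comes from a polynomial vector field. Thus $A\in J+(f)=J$.
\end{proof}

\section{Surfaces from plane arrangements}\label{s:arr}

\subsection{Set-up}

Let $\ell_1,\dots,\ell_d,w$ be linear forms in general position, that is, any four are independent. Put $F=\ell_1\cdots\ell_d$ and $S=\{F=w^d\}$. The singularities of $S$ at infinity are the $\binom d2$ points $\ell_i=\ell_k=w=0$, each of type $A_{d-1}$. Let
\[
Z=\{F_x=F_y=F_z=0\}\subset\A^3\setminus\{F=0\}
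\]
be the critical scheme. The affine singularities of $S$ are the points of $Z$ where $F=1$, and their Milnor numbers are the local lengths of $Z$.

The algebra $\OO(Z)$ and its link with the Gauss--Manin connection are well known in the theory of arrangements, see \cite{Va}. We need the following description.

\begin{Lemma}\label{lem:Z}
The scheme $Z$ is finite, and restriction $R_{d-4}\to\OO(Z)$ is bijective. In particular, $Z$ has length $\binom{d-1}3=h^{1,1}-\rho_0$.
\end{Lemma}

\begin{proof}
Let $E$ be the bundle of $1$-forms on $\PP^3$ with logarithmic poles along $Fw=0$. The section $\dd\log(F/w^d)$ has non-zero residues, so it does not vanish on the planes. Hence its zero scheme $Z$ is both complete and affine, thus finite. By \cite{DK} there is a resolution $0\to\OO(-1)^{d-3}\to\OO^d\to E\to0$. In the Koszul complex
\[
0\to\OO(-1)\to E(-1)\to(\Lambda^2E)(-1)\to\OO(d-4)\to\OO_Z\to0,
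\]
the first three terms are therefore resolved by sums of $\OO(-1),\OO(-2),\OO(-3)$. So they have no cohomology.
\end{proof}

\subsection{The Hodge structure}

Assume that $S$ has only rational double points. Let $Z'$ be the part of $Z$ supported off $S$. We regard $\OO(Z')$ as a summand of $\OO(Z)=R_{d-4}$. For $h\in\OO(Z')$ we have $hw^d\in\bar J$: at infinity $w^{d-1}$ lies in the local Jacobian ideal, and at the affine singularities $h$ does. Let $\theta(h)\in V^{1,1}$ be the $(1,1)$-part of $[hw^d]$.

\begin{Lemma}\label{lem:theta}
\begin{enumerate}
\item The map $\theta:\OO(Z')\to V^{1,1}$ is an isomorphism.
\item Let $\dot F=F\sum\dot\ell_i/\ell_i$ with linear forms $\dot\ell_i$, and suppose $\dot F\in\bar J$. For $h\in\OO(Z')$, the $(1,1)$-part of $[h\dot F]$ is $\theta(h\dot F/F)$, where the quotient is taken in $\OO(Z)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $A\in R_{2d-4}$ vanishes at the $\binom d3$ triple points of $F=0$ and that $A-gw^d\in J$ for some $g\in R_{d-4}$. We claim that $A=gF$ on $Z$. Write
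\[
A-gw^d\equiv a\,(F_w-d\,w^{d-1})\mod (F_x,F_y,F_z),\qquad a\in R_{d-3}.
\]
All partials of $F$ vanish at the triple points, and $w$ does not. So $d\cdot a-gw$ vanishes there. Each form $F/(\ell_i\ell_j\ell_k)$ is non-zero at exactly one triple point, and $\dim R_{d-3}=\binom d3$. Hence $d\cdot a=gw$ identically. Euler's relation now gives $A\equiv gF$, as claimed.

Taking $A=0$ and using Lemmas \ref{lem:res} and \ref{lem:Z}, we see that $\theta$ is injective. Both spaces have dimension $h^{1,1}-1-\mu(S)$, which proves (1). For (2), write the $(1,1)$-part of $[h\dot F]$ as $\theta(g)$ and take $A=h\dot F$.
\end{proof}

\subsection{Moving critical values}

Let the arrangement vary over an irreducible base, such that $S$ has only rational double points. Near a general parameter, each point $P\in Z$ moves holomorphically, and so does its critical value $F(P)$.

\begin{Proposition}\label{prop:move}
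Let $\lambda\in V$ be a divisor class on a very general member. If the critical value at $P\in Z'$ is not constant, then $\lambda\cdot\theta(h)=0$ for all $h\in\OO(Z')$ supported at $P$. If no point of $Z'$ has constant critical value, then $\rho(S)=1+\mu(S)$.
\end{Proposition}

\begin{proof}
The derivative of $F(P)$ along a tangent vector of the base is $\dot F(P)$, and we can choose the vector such that this is non-zero. Equisingularity gives $\dot F\in\bar J$. Differentiating $\lambda\cdot\omega_h=0$ yields $\lambda\cdot[h\dot F]=0$. Since $\dot F/F$ is a unit at $P$, the first claim follows from Lemma \ref{lem:theta}(2). In the second situation $\lambda$ is orthogonal to all of $V^{1,1}$, hence zero.
\end{proof}

\section{Picard numbers up to $\rho_0-(d-1)(d-2)$}\label{s:low}

In this range Lefschetz' original monodromy argument suffices.

\begin{Lemma}\label{lem:pencil}
Let $1\leq m\leq d-2$, and let $C,G\in\Q[x,y,z]$ be forms of degrees $d$ and $d-m$. Suppose that $C=0$ is a nodal curve with $s$ geometric components and $\delta$ nodes, and that $G$ vanishes at exactly $k$ of the nodes. Then some surface of degree $d$ over $\Q$ has Picard number $s+(m-1)\delta+k$.
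\end{Lemma}

\begin{proof}
Let $f=C+w^mG+w^{m+1}K$ with a general form $K\in\Q[x,y,z,w]$ of degree $d-m-1$. Consider the pencil $S_c=\{f=cw^d\}$, $c\in\C$, with affine parts $U_c$.

Near a node of $C$, the Morse lemma with parameter gives coordinates $X,Y,w$ with $f=XY+g(w)$. The order $n$ of $g$ is $m+1$ if $G$ vanishes at the node, and $m$ otherwise. Since $n<d$, every $S_c$ has local equation $XY=w^n$ after rescaling $X$. At its other points at infinity $S_c$ is smooth and transversal to $w=0$. So the pencil, together with its boundary, is locally trivial at infinity, and $\tilde S_c\setminus U_c$ has $s+(m-1)\delta+k$ components for general $c$.

On $\A^3$ the polynomial $f$ has general linear terms. Hence its critical points are non-degenerate and have distinct values. Up to homotopy, $\A^3$ arises from a smooth $U_c$ by attaching $3$-cells along vanishing cycles. Thus $H_1(U_c)=0$, and the vanishing cycles generate $H_2(U_c)$.

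Let $\lambda$ be a divisor class on a very general $\tilde S_c$ and $v$ a vanishing cycle. By the Picard--Lefschetz formula, $(\lambda\cdot v)v$ stays of type $(1,1)$. But for $h=w^{d-4}$, the period $\int_v\omega_h$ is asymptotic to a non-zero multiple of $(c-c_0)^{1/2}$ at the corresponding critical value $c_0$. Hence $\lambda\cdot v=0$, and $\lambda$ restricts to zero on $U_c$. By the exact sequence
\[
0=H^1(U_c)\to H^2(\tilde S_c,U_c)\to H^2(\tilde S_c)\to H^2(U_c),
\]
the boundary components form a basis of the divisor classes. Theorem \ref{thm:spec} provides a suitable $c\in\Q$.
\end{proof}

\begin{Proposition}\label{prop:low}
Every positive integer up to $\rho_0-(d-1)(d-2)$ is the Picard number of a surface of degree $d$ over $\Q$.
\end{Proposition}

\begin{proof}
For $r\leq d$ take $m=1$, a nodal union $C$ of $r$ smooth curves, and $G$ general.

Now put $r_m=d+(m-1)\binom d2$ and fix a smooth conic $q=0$ with a rational point. Let $1\leq m\leq d-2$, $0\leq a\leq d-m-2$ and $0\leq j\leq d-a-1$. Choose rational secants $L_1,\dots,L_d$ of the conic, no three concurrent, such that the points $L_i\cap L_{i+1}$ with $i\leq j$ are the only intersection points on the conic. Take
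\[
C=L_1\cdots L_d,\qquad G=q\,L_{d-a+1}\cdots L_d\,G_0
\]
with $G_0$ general. Then $k=\binom d2-\binom{d-a}2+j$. As $a$ and $j$ vary, Lemma \ref{lem:pencil} gives all integers from $r_m$ to $r_{m+1}-\binom{m+1}2$. For $m=d-2$ the upper end equals $\rho_0-(d-1)(d-2)$.

To fill the gaps, take $a=0$, $j<m$ and $t\leq e=\lfloor d/2\rfloor$. For $i\leq t$ replace $L_iL_{i+e}$ by $L_iL_{i+e}+\eps q$ with a small rational $\eps\neq0$. Since $e\geq2$, this smooths $t$ nodes off the conic and keeps the $j$ nodes on it. We obtain Picard number $r_m-tm+j$. These values cover $[r_m-em,r_m]$, and $em\geq\binom m2$.
\end{proof}

\section{Picard numbers $\rho_0$ through $\rho_0+d-1$}\label{s:mid}

\begin{Proposition}\label{prop:Aj}
Let $0\leq j\leq d-1$. There is an irreducible family of arrangements whose very general member has the following properties:
\begin{enumerate}
\item $\ell_1,\dots,\ell_d,w,x$ are in general position;
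\item the only affine singularity of $S$ is a point of type $A_j$ at the origin (none if $j=0$);
\item $\rho(S)=1+\mu(S)=\rho_0+j$.
\end{enumerate}
For each $0\leq e\leq d-j$, the family of surfaces has a parametrisation by a rational variety over $\Q$ on which $\ell_1,\dots,\ell_e$ are individually defined.
\end{Proposition}

For $j=0$ we take all arrangements. Scaling $\ell_1$ moves every critical value, so Proposition \ref{prop:move} applies. From now on let $j\geq1$.

\subsection{The family}

Let
\[
\psi(T)=\prod_{i=1}^d(1-\alpha_iT)\equiv1\mod T^{j+1}
\]
be general. The $\alpha_i$ are distinct and non-zero, and their power sums satisfy $s_1=\dots=s_j=0\neq s_{j+1}$. Give $\C^d$ the standard bilinear form, and write $\mathbf 1,\alpha,\alpha^2$ for the vectors with entries $1,\alpha_i,\alpha_i^2$. Put $W=\{\mathbf1,\alpha\}^\perp$ and choose $\beta\in W$ general. If $j\leq3$, choose $\gamma\in W$ general as well. If $j\geq4$, put $\gamma=\alpha^2\in W$. Define
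\[
\ell_i=w-\beta_ix-\gamma_iy-\alpha_iz.
\]

For the parametrisation, let $\alpha_1,\dots,\alpha_e$ be free and write $\psi=\psi_1\psi_2$ with $\psi_1=\prod_{i\leq e}(1-\alpha_iT)$. The congruence determines the coefficients of $\psi_2$ up to degree $j\leq d-e$ and leaves the others free. Write $\beta_i,\gamma_i$ as values at $\alpha_i$ of polynomials of degree less than $d$. Their coefficients are subject to linear conditions only. So the parameter space is rational over $\Q$.

\subsection{General position}

For (1) we need all maximal minors of the matrices with columns
\[
(\alpha,\gamma),\quad(\mathbf1,\alpha,\gamma),\quad(\alpha,\gamma,\beta),\quad(\mathbf1,\alpha,\gamma,\beta)
\]
to be non-zero. For the first two this is clear if $\gamma=\alpha^2$. In all other cases the last column is general in $W$. The minor is its product with a vector $c$ of cofactors, and $c\neq0$ if we treat the matrices in the given order. Either $c$ has two zero entries, or it has a zero entry and is orthogonal to $\mathbf1$. A non-zero vector $A\mathbf1+B\alpha$ has at most one zero entry, and none if it is orthogonal to $\mathbf1$. So $c\notin W^\perp$, as required.

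\subsection{The singularity}\label{ss:sing}

Near the origin $S$ is the zero set of
\[
-\log F=\sum_{k\geq2}\frac1k\sum_i(\beta_ix+\gamma_iy+\alpha_iz)^k.
\]
First let $j\leq3$. The bilinear form has rank at least $d-3\geq2$ on $W$, so $Q=\langle\beta x+\gamma y,\beta x+\gamma y\rangle$ is non-degenerate. Give $x,y,z$ the weights $\frac{j+1}2,\frac{j+1}2,1$. For $j=1,2$ the leading part is $\frac12Q+\frac{s_{j+1}}{j+1}z^{j+1}$. For $j=3$ it is
\[
\tfrac12Q+\langle\beta x+\gamma y,\alpha^2\rangle z^2+\tfrac14s_4z^4.
\]
This quadratic form in $x,y,z^2$ is non-degenerate, as one sees by specialising to $\gamma=\alpha^2$ and a non-isotropic $\beta\perp\gamma$. In each case we obtain type $A_j$.

For $j\geq4$ use the weights $j-1,2,1$. The leading part is
\[
\langle\beta,\alpha^2\rangle\,x(y+z^2)+s_{j+1}\,p(y,z),
\]
where $p$ is the part of weight $j+1$ of $-\log(1-y-z)$. Here $\langle\beta,\alpha^2\rangle\neq0$, and
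\[
p(-z^2,z)=\frac{2\cos((j+1)\pi/3)}{j+1}\,z^{j+1}\neq0.
\]
So the type is again $A_j$.

\subsection{The other critical values}

By Proposition \ref{prop:move}, claims (2) and (3) follow once we know that no point $P\in Z$ other than the origin has constant critical value. Suppose that $P$ does, and let $u$ be the vector with entries $1/\ell_i(P)$. As $P$ is critical, $u$ is orthogonal to $\alpha,\beta,\gamma$.

We claim that $u\in W^\perp$. Varying $\beta$ gives $x(P)\langle\dot\beta,u\rangle=0$ for all $\dot\beta\in W$. This settles the case where $x(P)$ is not identically zero. Otherwise $P$ is a critical point of $F|_{x=0}$ with non-zero value. There are finitely many of these, as in Lemma \ref{lem:Z}, and they do not depend on $\beta$. So $u$ does not depend on $\beta$, and $\langle\beta,u\rangle=0$ proves the claim.

Write $u=A\mathbf1+B\alpha$. From $d=\sum u_i\ell_i(P)=\sum u_i$ we get $A=1$, and $B\neq0$ since $P$ is not the origin. Moreover
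\[
d=\sum\ell_i(P)=\sum\frac1{1+B\alpha_i},
\]
which means $\psi'(-B)=0$. Thus $1/F(P)=\psi(-B)$ is the value of $\psi$ at a non-zero critical point. It changes when we vary the coefficient of $T^d$ in $\psi$. This contradiction completes the proof of Proposition \ref{prop:Aj}. \qed

\begin{Example}
For $d=5$ and $j=4$ we find the quintic
\[
\prod_{\zeta^5=1}(w-\zeta^3x-\zeta^2y-\zeta z)=w^5.
\]
It has eleven points of type $A_4$, so $\rho=45$.
\end{Example}

\section{The remaining Picard numbers below $\rho_0$}\label{s:def}

We now deform away some singularities at infinity and check which divisor classes survive. This is in the spirit of the deformations in \cite{S2}, with periods in place of reduction modulo $p$.

\subsection{Deforming singularities}

Let $S$ be a very general surface from Proposition \ref{prop:Aj}. Divide $\ell_1,\dots,\ell_e$ into blocks of two or three. Number the forms within a block from $1$, and replace their product by one of the following polynomials. The last column is explained below.
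\[
\begin{array}{c|l|c}
\text{type}&\text{polynomial}&m\\ \hline
\mathrm{I}&\ell_1\ell_2+\eps_1x^2&0\\
\mathrm{II}&\ell_1\ell_2+\eps_1xw&1\\
\mathrm{III}&\ell_1\ell_2\ell_3+x^2(\eps_1\ell_1+\eps_2\ell_2+\eps_3\ell_3)&0,0,0\\
\mathrm{IV}&\ell_1\ell_2\ell_3+xw(\eps_1\ell_1+\eps_2\ell_2+\eps_3w)&1,1,2
\end{array}
\]
Different blocks have independent parameters. Let $F_\eps$ be the resulting form of degree $d$ and $S_\eps=\{F_\eps=w^d\}$.

If $j\geq1$, we also correct $\beta_1,\beta_2$ by linear functions of $\eps$ so that the monomials $x$ and $xz$ remain absent from $\log F_\eps$. There is a unique way to do this, since $\alpha_1\neq\alpha_2$. Then $\log F_\eps-\log F$ lies in the ideal $x\cdot(x,y,z^2)$. By the weights in \ref{ss:sing}, the origin keeps its type $A_j$ for small $\eps$.

Let $\Sigma$ be the set of points at infinity where two planes of the same block meet, and put $t=\#\Sigma$. The other points of type $A_{d-1}$ persist, because $F_\eps$ still has two transversal branches there. To $P\in\Sigma$ we attach a parameter $\eps_P$: in a pair it is $\eps_1$, and in a triple it carries the index of the plane missing $P$.

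Work in the chart $x=1$ near $P=\{\ell_i=\ell_k=w=0\}\in\Sigma$. The Morse lemma with parameters gives $F_\eps=XY+g(w,\eps)$, where $X=\ell_i$ and $Y=F/\ell_i$ for $\eps=0$. The function $g$ vanishes when the parameters of the block do. Its linear part in $\eps$ is that of $F_\eps$, restricted to the line $\ell_i=\ell_k=0$. With $m$ as in the table, $g$ is divisible by $w^m$: for $m\geq1$ the curve at infinity is singular at $P$, and for $m=2$ so is the surface $F_\eps=0$. Hence
\begin{equation}\label{eq:g}
g=w^m\bigl(c_P\eps_P+O(|w||\eps|+|\eps|^2)\bigr),\qquad c_P\neq0,
\end{equation}
where $|\eps|=\max|\eps_P|$.

We restrict to the connected open set of small $\eps$ with all $|\eps_P|>|\eps|/2$. There $w^d-g$ has an $m$-fold root at $0$ and $d-m$ simple roots
\[
w_n=\zeta^n(c_P\eps_P)^{1/(d-m)}(1+o(1)),\qquad\zeta=\exp(2\pi i/(d-m)).
\]
So $P$ is smoothed, except that a node remains if $m=2$.

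\begin{Proposition}\label{prop:def}
Let $n_2$ and $n_4$ be the numbers of blocks of types $\mathrm{II}$ and $\mathrm{IV}$. For very general $\eps$,
\[
\rho(S_\eps)=\rho_0+j-t(d-1)+n_2+3n_4.
\]
\end{Proposition}

\begin{proof}
We have $\mu(S_\eps)=\mu(S)-t(d-1)+n_4$. By \eqref{eq:rho}, we must show that the divisor classes in $V(S_\eps)$ have rank $n_2+2n_4$.

\emph{Lower bound.} For a block of type II or IV, the lines $L_i=\{\ell_i=w=0\}$ lie on $S_\eps$. The classes $L_i-H/d\in V(S_\eps)$ of such a block sum to zero. Two of the lines meeting at a point $XY=w^n$ have intersection number $1/n$, so the corresponding classes have product $1/n-1/d$. This is positive within a block and zero between blocks. The Gram matrix of a block is thus the negative Laplacian of a connected weighted graph. It has rank $1$ for type II and rank $2$ for type IV.

\emph{Upper bound.} Let $\lambda\in V(S_\eps)$ be a divisor class. By simultaneous resolution it specialises to a divisor class on $\tilde S$. Since $\rho(S)=1+\mu(S)$, this gives $\lambda=\sum_{P\in\Sigma}\lambda_P$ with cycles $\lambda_P$ supported near $P$.

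Near $P$ the surface is the conic bundle $XY=w^d-g$ over a disc. Its second rational homology consists of the combinations of degree zero of the distinct roots of $w^d-g$. Integrating $\omega_{x^{d-4}}$ over the circles in the fibres gives a form $\varphi(w,\eps)\,\dd w$ with $\varphi$ holomorphic. Up to a non-zero constant,
\begin{equation}\label{eq:phi}
\varphi(w,0)\equiv(\ell_i\ell_k/F)|_{\ell_i=\ell_k=0}\mod w^d.
\end{equation}
For $1\leq s\leq d-3$, the periods of $\omega_h$ with $h=w^{s-1}x^{d-3-s}$ are the integrals of $w^{s-1}\varphi\,\dd w$ between roots.

Turning $\eps_P$ once around $0$ permutes the $w_n$ at $P$ cyclically and fixes the roots at the other points. Under this monodromy $\lambda$ changes by a class $\sum a_n(w_n)$ with $\sum a_n=0$, which stays of type $(1,1)$. The leading terms of its periods as $\eps\to0$ give
\[
\sum_na_n\zeta^{ns}=0\qquad(0\leq s\leq d-3).
\]
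The $a_n$ are real and $d\geq5$, so this also holds for $s=-1,-2$. Hence all $a_n$ vanish, and $\lambda_P$ is invariant. That is, $\lambda_P=0$ if $m=0$, and otherwise $\lambda_P$ is a multiple of $\eta_P=\sum_n((w_n)-(0))$. This bounds the rank by $n_2+3n_4$.

It remains to find one relation for each block of type IV. By the residue theorem and integration by parts, the period of $\omega_{x^{d-4}}$ over $\eta_P$ is
\[
\sum_n\int_0^{w_n}\varphi\,\dd w=-\frac1{2\pi i}\oint\varphi\,\log(1-g/w^d)\,\dd w.
\]
This is holomorphic at $\eps=0$, with first derivatives $\Res_{w=0}(\varphi\,\partial_\eps g/w^d)$. Differentiate $\lambda\cdot\omega_{x^{d-4}}=0$ at $\eps=0$ with respect to the parameter $\eps_3$ of the block. We obtain a linear relation between the coefficients of the three $\eta_P$ of this block alone. By \eqref{eq:phi}, the point on $\ell_1=\ell_2=0$ enters with a non-zero multiple of $\Res_{w=0}(w^{2-d}/\ell_3)$. On that line $\ell_3=a+bw$, where $ab\neq0$ by Proposition \ref{prop:Aj}(1). So the residue is non-zero and the relation is non-trivial.
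\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

The upper end of the range is $\rho_0+d-1$. Proposition \ref{prop:Aj} and Theorem \ref{thm:spec} give the values from $\rho_0$ on. In view of Proposition \ref{prop:low}, it remains to realise
\[
\rho_0-t(d-1)+k\qquad(1\leq t\leq d-2,\quad0\leq k\leq d-2).
\]
Write $t=3a+b$ with $0\leq b\leq2$, and use $a$ triples and $b$ pairs. They involve $e=t+b\leq d$ planes. For $0\leq j\leq d-e$ and $0\leq n_2\leq b$, the sum $j+n_2$ takes all values from $0$ to $d-t\geq2$. With $0\leq n_4\leq a$, the sum $j+n_2+3n_4$ therefore takes all values from $0$ to $d-b\geq d-2$. Since $j\leq d-e$, the surfaces $S_\eps$ form a family over a rational variety over $\Q$. Proposition \ref{prop:def} and Theorem \ref{thm:spec} conclude the proof. \qed

\section{Higher Picard numbers}\label{s:high}

To go further, we need a positive proportion of the critical points to lie on $S$. We achieve this on the symmetric cube of the affine line.

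\begin{Theorem}\label{thm:sym}
Let $v_2,\dots,v_{d-1}\in\C^\times$, with no value occurring more than $(d-1)/2$ times. Let $\nu$ be the number of triples $i<j<k$ with $v_iv_jv_k=1$. Then there is a surface \eqref{eq:S} whose affine singularities are $\nu$ nodes and whose Picard number is exactly $\rho_0+\nu$.
\end{Theorem}

The proof occupies \ref{ss:poly} to \ref{ss:coll}.

\subsection{A family of polynomials}\label{ss:poly}

\begin{Lemma}\label{lem:poly}
There is a family of monic polynomials $\phi(u)$ of degree $d$ over a smooth irreducible curve $B$, with critical points $p_1,\dots,p_{d-1}\in\OO(B)$ of sum zero, such that:
\begin{enumerate}
\item $\phi(p_i)=v_i$ for $i\geq2$, while $v_1=\phi(p_1)$ is not constant;
\item the $p_i$ are distinct in general, and for each $i\geq2$ there is a point of $B$ where $p_1=p_i$ is the only coincidence.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal A$ be the space of all tuples $(\phi,p_1,\dots,p_{d-1})$ with $\phi'=d\prod(u-p_i)$ and $\sum p_i=0$. The critical values define a map $\mathcal A\to\C^{d-1}$. It is finite, since it is weighted homogeneous and only $u^d$ maps to $0$. It is \'etale where the $p_i$ are distinct, since its differential is $\dot\phi\mapsto(\dot\phi(p_i))_i$. So fixing $v_2,\dots,v_{d-1}$ cuts out a curve in $\mathcal A$ which is smooth at such points. We have to select a component.

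By a theorem of Thom \cite{Th} (see also \cite{LZ}), any prescribed ramification over finitely many points of $\C$, of total order $n-1$, is realised by a polynomial of degree $n$. Hence there is a polynomial $\chi$ of degree $d-1$ with simple critical points $c_2,\dots,c_{d-1}$ and $\chi(c_i)=v_i$.

Choose a half-line from a point $v_1$ to $\infty$ which avoids the other $v_i$, and a lift of it under $\chi$. Cut the source of $\chi$ along the lift, cut a new copy of $\C$ along the half-line, and glue crosswise. The resulting cover has degree $d$ and genus $0$ and is totally ramified at $\infty$. So it is a polynomial, with simple critical points over $v_1,\dots,v_{d-1}$.

Any two such choices can be joined continuously. Indeed, we can shorten the half-line until it lies far out and then move it along a large circle, whose preimage under $\chi$ is connected. Thus all these covers are represented on one component of our curve. Let $B$ be its normalisation.

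For (2), let $v_1$ tend to $v_i$ along a half-line whose lift ends at $c_i$. The new sheet is joined to one of the two sheets meeting at $c_i$. In the limit, this transposition in the local monodromy at $v_i$ becomes a $3$-cycle, and all others are unchanged.
\end{proof}

\subsection{The arrangement}

Identify $\A^3$ with the symmetric cube of the $u$-line by the elementary symmetric functions of $u_1,u_2,u_3$. Put
\[
F=\phi(u_1)\phi(u_2)\phi(u_3).
\]
Each root $a$ of $\phi$ gives an affine linear factor $\prod_n(u_n-a)$. If $v_1\neq0$, the roots are distinct, and Vandermonde's determinant shows that these factors and $w$ are in general position.

For distinct indices, the point $P_{ijk}=\{p_i,p_j,p_k\}$ is critical with value $v_iv_jv_k$. By Lemma \ref{lem:Z}, for general $b\in B$ these points make up all of $Z$, and $Z$ is reduced. So the affine singularities of $S_b$ are $\nu$ nodes.

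Let $\mathrm{vol}$ be the standard volume form of $\A^3$. For polynomials $f_1,f_2,f_3$ in $u$ of degree at most $d-2$, define $h=f_1\wedge f_2\wedge f_3$ by
\[
h\,\mathrm{vol}=\det(f_m(u_n))\,\dd u_1\,\dd u_2\,\dd u_3.
\]
Then $h$ is symmetric of degree at most $d-4$ in each $u_n$, so $h\in R_{d-4}$. With $q_i=\phi'/(u-p_i)$, the element $h_{ijk}=q_i\wedge q_j\wedge q_k$ is non-zero at $P_{ijk}$ and vanishes at all other points of $Z$.

Let $\lambda\in V$ be a divisor class on a very general $S_b$, and transport it along $B$. We have to show that $\lambda=0$. Each line $L$ at infinity satisfies $d\cdot L\sim H$ on $S_b$. So $\lambda$ is orthogonal to these lines and to the exceptional curves, and it is represented by a cycle in $S_b^\circ\cap\A^3$. Integrating over a tube around this cycle, put
\[
\pi(h)=\int\frac{h\,\mathrm{vol}}{(F-1)^2},\qquad\pi_{ijk}=\pi(h_{ijk}).
\]
For $h\in\OO(Z')$ this is a fixed non-zero multiple of $\lambda\cdot\theta(h)$. Since $v_1$ moves, Proposition \ref{prop:move} gives
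\begin{equation}\label{eq:one}
\pi_{1jk}=0\qquad\text{for all }j,k.
\end{equation}
By Lemma \ref{lem:theta}(1), it remains to prove $\pi_{ijk}=0$ when $i,j,k\geq2$ and $v_iv_jv_k\neq1$. Fix such a triple.

\subsection{The Gauss--Manin equation}

A tangent vector $\dot\phi$ to $B$ has degree at most $d-2$ and vanishes at $p_2,\dots,p_{d-1}$. We normalise it as $\dot\phi=q_1$. For $i\geq2$ put
\[
g_i=\frac{q_i}{u-p_1}=\frac{q_i-q_1}{p_i-p_1}.
\]
Differentiating $\phi'(p_i)=0$ gives $\dot p_i=-1/(p_i-p_1)$. From this one computes
\begin{align}
\dot q_i-g_i'&=\frac{\dot\phi+\dot p_i\phi'}{(u-p_i)^2}=\frac{q_1-q_i}{(p_i-p_1)^2},\label{eq:q}\\
\bigl(\log\phi''(p_i)\bigr)^{\textstyle\cdot}&=-\frac2{(p_i-p_1)^2}.\label{eq:hess}
\end{align}

The vector field $\xi=\sum_n(u_n-p_1)^{-1}\partial/\partial u_n$ satisfies $\xi F=\dot F$. Let $\sigma$ be the contraction of $h_{ijk}\mathrm{vol}$ with $\xi$. Since $u-p_1$ divides $q_i,q_j,q_k$, this is a symmetric polynomial $2$-form. Hence it is regular on the symmetric cube \cite{So}. We have $\dd F\wedge\sigma=\dot Fh_{ijk}\mathrm{vol}$, and therefore
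\[
\left(\frac{h_{ijk}\mathrm{vol}}{(F-1)^2}\right)^{\textstyle\cdot}
=\frac{\dot h_{ijk}\mathrm{vol}-\dd\sigma}{(F-1)^2}+\dd\,\frac{\sigma}{(F-1)^2}.
\]
The form $\dot h_{ijk}\mathrm{vol}-\dd\sigma$ corresponds to the sum of the three wedge products in which one factor $q_n$ of $h_{ijk}$ is replaced by $\dot q_n-g_n'$. So \eqref{eq:one} and \eqref{eq:q} give
\[
\dot\pi_{ijk}=-\pi_{ijk}\sum_{n\in\{i,j,k\}}\frac1{(p_n-p_1)^2}.
\]
By \eqref{eq:hess}, there is a constant $\kappa$ with
\begin{equation}\label{eq:kappa}
\pi_{ijk}^2=\kappa\,\phi''(p_i)\,\phi''(p_j)\,\phi''(p_k).
\end{equation}

\subsection{Colliding critical points}\label{ss:coll}

Let $b$ approach a point $b_0$ where $p_1=p_i$ is the only coincidence. The polynomial
\[
h=g_i\wedge q_j\wedge q_k=\frac{h_{ijk}-h_{1jk}}{p_i-p_1}
\]
is holomorphic in $b$ at $b_0$. Near $b_0$, the functions $\phi''(p_j)$, $\phi''(p_k)$ and $\phi''(p_i)/(p_i-p_1)$ are units. Hence \eqref{eq:one} and \eqref{eq:kappa} give
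\begin{equation}\label{eq:pole}
\pi(h)^2=\frac{\kappa\cdot\text{unit}}{p_i-p_1}.
\end{equation}
We now show that $\pi(h)$ stays bounded.

At $b_0$ the arrangement is still in general position, and the critical points merge at most in pairs. So the affine singularities $Q$ of $S_{b_0}$ have type $A_1$ or $A_2$. Choose small balls around them. The links are rational homology spheres, so our cycle splits over $\Q$ into a cycle outside the balls and cycles $\lambda_Q$ inside them. The first contributes a function to $\pi(h)$ which is holomorphic at $b_0$.

The relative critical scheme in $\A^3\times B$ is a local complete intersection curve and is generically reduced. Hence it is reduced. The polynomial $h$ vanishes on all its branches except $P_{ijk}$ and $P_{1jk}$. These two tend to a point with $F=v_iv_jv_k\neq1$, which is not on $S_{b_0}$. Thus near $(Q,b_0)$ we have $h\in(F_x,F_y,F_z)$, that is, $h\,\mathrm{vol}=\dd F\wedge\tau$ with a holomorphic family of $2$-forms $\tau$. By Stokes' theorem, the contribution of $\lambda_Q$ is a constant multiple of
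\[
\int_{\lambda_Q}\Res\frac{\dd\tau}{F-1}.
\]
This is bounded, because the integrand becomes a holomorphic relative $2$-form on a simultaneous resolution.

Now \eqref{eq:pole} forces $\kappa=0$. Hence $\pi_{ijk}=0$, and $\lambda=0$. Theorem \ref{thm:sym} follows from \eqref{eq:rho}. \qed

\subsection{Proof of Theorem \ref{thm2}}

By Theorem \ref{thm1} we may assume that $\nu=r-\rho_0$ is positive. Then
\[
0<\nu\leq\tfrac1{12}d^3-2d^{5/2}+d^2,
\]
which implies $\sqrt d>23$. By Theorem \ref{thm:sym} and \ref{ss:spec}, it suffices to find admissible values $v_2,\dots,v_{d-1}$ with exactly $\nu$ triples of product $1$.

As in Chmutov's use of Chebyshev polynomials \cite{Ch}, most values will be $\pm1$. Taking each of $1$ and $-1$ exactly $a$ times gives
\[
N(a)=\binom a3+a\binom a2=\tfrac13a(a-1)(2a-1)
\]
triples. Choose $a$ with $N(a)\leq\nu<N(a+1)=N(a)+2a^2$ and write
\[
\nu=N(a)+aq+s,\qquad0\leq q<2a,\quad0\leq s<a.
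\]
Every integer $k\geq0$ is a sum $mn+m'n'$ of products of non-negative integers with $m+n+m'+n'\leq3\sqrt k+2$. For $k>0$ this follows from division by $\lfloor\sqrt k\rfloor$ with remainder. Apply it to $q$ and $s$, and add the following values, using new prime numbers $p,p'$ each time:
\begin{itemize}
\item for each product $mn$ in $q$, take $m$ copies of $p$ and $n$ copies of $1/p$;
\item for each product $mn$ in $s$, take $m$ copies of $p$, $n$ copies of $p'$ and one copy of $1/(pp')$.
\end{itemize}
The first step adds exactly $amn$ triples of product $1$, and the second adds exactly $mn$. So there are $\nu$ triples in total, and we have used at most $2a+6\sqrt{2a}+6$ values. Moreover
\[
(2a-2)^3\leq12\nu\leq d^3-3d^2(6\sqrt d+10)\leq(d-6\sqrt d-10)^3,
\]
where the middle inequality holds since $\sqrt d\geq7$. Hence $2a+6\sqrt{2a}+6\leq d-2$. We complete the list to $d-2$ values by further distinct primes, which creates no new triples. No value occurs more than $\max(a,\sqrt d+2)\leq(d-1)/2$ times. This proves Theorem \ref{thm2}. \qed

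\end{document}
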